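# Algebraic independence of higher-order Painlevé transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Sasano and Fuji–Suzuki–Tsuda systems are analogues of order $2n$ of the sixth Painlevé equation. They arise from Drinfeld–Sokolov hierarchies of types $D^{(1)}_{2n+2}$ and $A^{(1)}_{2n+1}$. For these systems and the Garnier system, for every $n$ and generic parameters, we prove that any $k$ distinct solutions generate a field of transcendence degree $2nk$. Consequently the systems are strongly minimal, and no solution can be expressed through linear differential equations, abelian functions and nonlinear equations of lower order.

## 1. Introduction

Fuji and Suzuki [FS1] derived the sixth Painlevé equation $P_{\rm VI}$ from a Drinfeld–Sokolov hierarchy of type $D_4^{(1)}$. The same construction gives two families of higher order: the Sasano systems [FS2] and the Fuji–Suzuki–Tsuda (FST) systems [Su, Ts]. Since Painlevé, the purpose of finding such equations has been to define new functions. We prove that these two families, and the classical Garnier systems, do so.

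### The systems

Let $\mathcal T$ be the space of $t=(t_1,\dots,t_{m-3})$ such that these points and $t_{m-2}=0$, $t_{m-1}=1$, $t_m=\infty$ are distinct. Fix semisimple conjugacy classes $\mathcal O_1,\dots,\mathcal O_m\subset\mathfrak{gl}_r(\mathbb C)$. Let $\theta_{ij}$ be the distinct eigenvalues of $\mathcal O_i$ and $r_{ij}$ their multiplicities, with $\sum r_{ij}\theta_{ij}=0$. The Schlesinger equations
$$dL_i=\sum_{j<m,\ j\ne i}[L_j,L_i]\,d\log(t_i-t_j)\qquad(i<m)\tag{1}$$
define commuting vector fields on $\mathcal P\times\mathcal T$, where
$$\mathcal P=\Big\{(L_i)\in\prod\mathcal O_i:\ \sum L_i=0\Big\}\big/GL_r .$$
We study the following cases.

| System | $m$ | $r$ | Multiplicities |
|---|---|---|---|
| Sasano | $4$ | $2n$ | $(n,n),(n,n),(2n-1,1),(1^{2n})$ |
| FST | $4$ | $n+1$ | $(1^{n+1}),(n,1),(n,1),(1^{n+1})$ |
| Garnier | $n+3$ | $2$ | $(1,1),\dots,(1,1)$ |

For these identifications see [FISS, Ts]. In each case $\dim\mathcal P=2n$, and $n=1$ gives $P_{\rm VI}$.

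The system depends only on the differences $\theta_{ij}-\theta_{i1}$, $j\ge2$. Call it **generic** if no nontrivial integer linear combination of these differences is an algebraic number. This holds, for example, when they are algebraically independent over $\mathbb Q$.

A **solution** is a point $y$ of $\mathcal P$ that satisfies (1) and has coordinates in a differential field extension of $\mathbb C(t)$, such as a field of meromorphic functions. We write $K(y)$ for the field generated over $K$ by its coordinates.

### Results

**Theorem 1.** *Let $y_1,\dots,y_k$ be distinct solutions of a generic Sasano, FST or Garnier system of order $2n$. Then*
$$\operatorname{trdeg}_{\mathbb C(t)}\mathbb C(t)(y_1,\dots,y_k)=2nk .$$

**Corollary 2.** *Let $y$ be any solution of such a system.*

1. *(Strong minimality.) For every differential field $K\supset\mathbb C(t)$, the transcendence degree of $K(y)$ over $K$ is $0$ or $2n$.*
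2. *(Irreducibility.) Let $\mathbb C(t)=K_0\subset\dots\subset K_s$ be differential fields, where each step is strongly normal or has transcendence degree less than $2n$. Then $y$ is not algebraic over $K_s$.*

Strongly normal extensions cover linear equations of any order and abelian functions. For $n\ge2$, the tower may also use all six Painlevé equations and all lower members of the three families.

The usual Hamiltonian forms take $2n$ independent rational functions on $\mathcal P\times\mathcal T$ as coordinates. Such a coordinate map is finite étale over a Zariski open set. So the results apply to all solutions of the Hamiltonian form on which one fixed nonzero polynomial does not vanish identically.

Some condition on the parameters is necessary, because special parameters admit hypergeometric and algebraic solutions. We do not determine the exact exceptional set, and we do not treat confluent systems.

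### Previous work

Irreducibility of the first Painlevé equation is due to Nishioka [Ni1] and Umemura [Um]. For $P_{\rm VI}$ it is due to Watanabe [Wa] and, in Malgrange's sense, to Cantat and Loray [CL]. Independence of distinct solutions was proved for $P_{\rm I}$ by Nishioka [Ni2], and for the other five equations with algebraically independent parameters by Nagloo and Pillay [NP] and Nagloo [Na]. Thus the case $n=1$ of Theorem 1 is essentially known.

In higher order, the closest results I know are classifications of rational solutions [Ma] and non-integrability theorems for particular four-dimensional degenerate Sasano systems [St]. To my knowledge, Theorem 1 and both parts of Corollary 2 are new for every $n\ge2$ in all three families.

### Method

An algebraic relation among $k$ solutions gives a braid-invariant subvariety of $M^k$, where $M$ is the variety of monodromy data. This subvariety is only analytic, because the Riemann–Hilbert map is transcendental.

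We first prove that every braid orbit in $M$ is Zariski dense. In higher rank this comes from a transcendence degree count in a polynomial model of $M$. We then pass to analytic subvarieties, using the fact that those coming from algebraic relations carry no nonconstant bounded holomorphic functions.

The use of braid dynamics to prove irreducibility comes from [CL], and the description of Dehn twists as rotations comes from Goldman [G2]. The polynomial model is suggested by the monodromy matrix of a classical spin chain. Orbit closures and finite orbits in rank two have been studied in depth [CL, GT, LLL, BM]; we give a short direct proof of the rank two facts we need. For general links between independence and minimality, see [FJM].

## 2. Monodromy and twists

Put $\lambda_{ij}=\exp(2\pi\sqrt{-1}\,\theta_{ij})$. Until Section 8 we assume:

**(I)** The ratios $\lambda_{ij}/\lambda_{i1}$, $j\ge2$, are algebraically independent over $\mathbb Q$.

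Let $M$ be the variety of tuples $\rho=(M_1,\dots,M_m)$ up to conjugation, where $M_1\cdots M_m=1$ and $M_i$ is semisimple with eigenvalues $\lambda_{ij}$ of multiplicities $r_{ij}$.

Suppose that $\prod\lambda_{ij}^{r'_{ij}}=1$, where $\sum_jr'_{ij}=r'$ for all $i$ and $0<r'<r$. Then $\prod\lambda_{ij}^{rr'_{ij}-r'r_{ij}}=1$, so (I) forces $rr'_{ij}=r'r_{ij}$. This is impossible because some $r_{ij}=1$. Hence all tuples are irreducible, and the classes are generic in the sense of [HLR]. By that work, $M$ is a smooth irreducible affine variety of dimension $2n$.

A *braid move* is the substitution $(M_i,M_{i+1})\mapsto(M_iM_{i+1}M_i^{-1},M_i)$ or its inverse. It is a change of generating loops on the punctured sphere. The pure mapping class group $\Gamma=\pi_1(\mathcal T)$ acts algebraically on $M$, and diagonally on $M^k$. Call a subset **invariant** if some finite-index subgroup of $\Gamma$ preserves it. We may multiply the $M_i$ by scalars with product $1$ without changing the action.

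After braid moves, any simple closed curve $\gamma$ has monodromy $g=M_i\cdots M_j$. For $h$ commuting with $g$, let $h\cdot\rho$ be the tuple obtained by conjugating $M_i,\dots,M_j$ by $h$. The Dehn twist along $\gamma$ acts by $\rho\mapsto g\cdot\rho$. For $\phi$ commuting with $g$, put
$$X_\phi=\tfrac{d}{ds}\big|_{s=0}\,e^{s\phi}\cdot\rho\in T_\rho M .$$
The variety $M$ has a $\Gamma$-invariant algebraic symplectic form $\omega$ which, with suitable orientation conventions, satisfies Goldman's formula [G1, AMM]:
$$\omega(X_{g^l},\,\cdot\,)=\tfrac1l\,d\operatorname{tr}g^l\qquad(l\ge1).\tag{2}$$
We write $H_f$ for the Hamiltonian vector field of a function $f$.

### Twist functions

Suppose that $\gamma$ surrounds two punctures with monodromies $S,R$. Assume that $S$ has two eigenvalues and that, after rescaling, $R=1+x\xi$ for a vector $x$ and a covector $\xi$. Split $x=x_++x_-$ along the eigenspaces of $S$.

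The sum $\xi x_++\xi x_-=\det R-1$ is fixed. So $\xi x_+$ and $\xi x_-$ are affine functions of $\operatorname{tr}g$, and both are nonzero outside two exceptional values of $\operatorname{tr}g$. In that case $\mathbb C^r=U\oplus U'$, where
$$U=\langle x_+,x_-\rangle,\qquad U'=\ker\xi\cap\ker\xi S .$$
Both summands are stable under $S$ and $R$, and $R=1$ on $U'$.

The eigenvalues $a_1,a_2$ of $g|_U$ have fixed product. Thus $f=(a_1+a_2)/\sqrt{a_1a_2}$ is an affine function of $\operatorname{tr}g$, and is regular on $M$. We call $f$ a **twist function** and denote the Dehn twist by $\tau_f$.

If $a_1\ne a_2$, let $\pi$ be the projector onto the $a_1$-eigenline in $U$, along the other eigenline and $U'$. Put $\rho_\zeta=(1+(\zeta-1)\pi)\cdot\rho$. The matrix $a_2\oplus S|_{U'}$ commutes with $S$ and $R$, so
$$\tau_f^l\rho=\rho_{(a_1/a_2)^l},\qquad H_f(\rho)\in\mathbb C^*X_\pi .\tag{3}$$
In particular, $\rho$ is periodic under $\tau_f$ whenever $f(\rho)$ is a non-exceptional element of $2\cos(\pi\mathbb Q)\cap(-2,2)$. Denote this dense subset of $(-2,2)$ by $\Theta_f$.

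**Lemma 3.** *Let $Y$ be any quasi-projective algebraic structure on the complex manifold $M$. Let $W\subset Y$ be an irreducible closed subvariety preserved by a positive power of $\tau_f$. Then either $f$ is constant on $W$, or $H_f$ is tangent to $W$ at every smooth point.*

*Proof.* Suppose that $f$ is nonconstant on $W$. Bounded holomorphic functions on $W_{\rm reg}$ are constant, since they extend to a smooth compactification. As $\mathbb P^1\setminus[-1,1]$ is conformally a disc, the open set $f(W_{\rm reg})$ meets $[-1,1]$. It therefore contains a subinterval of $(-2,2)$.

For all but countably many values of $f$ in this interval, $a_1/a_2$ has modulus $1$ and infinite order. By (3), $W$ then contains the circle $\{\rho_\zeta:|\zeta|=1\}$, so $H_f$ is tangent to $W$ at $\rho$. The tangency locus is thus an analytic subset of the connected manifold $W_{\rm reg}$ containing uncountably many disjoint hypersurfaces. It is all of $W_{\rm reg}$. ∎

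Sections 3–6 prove the following.

**Theorem 4.** *Under (I), in all three families:*

* **(H1)** *The only nonempty invariant Zariski closed subset of $M$ is $M$.*
* **(H2)** *There is a family $\mathcal F$ of nonconstant twist functions whose differentials span $T^*M$ on a nonempty Zariski open set. The graph on $\mathcal F$ that joins $f$ to $f'$ when $\{f,f'\}\not\equiv0$ is connected.*
* **(H3)** *Some Dehn twist $\tau$ has infinitely many periodic points and a fixed point $\rho_0$ with the following property. If $\tau^e\rho=\rho$ with $e\ge1$, and $d\tau^e$ has the same eigenvalues at $\rho$ and $\rho_0$, then $\rho=\rho_0$.*

## 3. A polynomial model for the FST and Sasano cases

For a function $u(z)$, write $\bar u(z)=u(1/z)$.

**FST case.** Put $N=n+1$. Rescale so that $M_2-1$ and $M_3-1$ have rank one. Let $\mu_1,\dots,\mu_{2N}$ be the eigenvalues of $M_1$ and $M_4^{-1}$, and put $\delta=\det M_1M_2$. Multiply $M_1$ and $M_4^{-1}$ by a common scalar transcendental over all the eigenvalues. By (I), the numbers $\mu_1,\dots,\mu_{2N},\delta$ are then algebraically independent. Put
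$$g=M_1M_2,\qquad g'=M_1M_3,$$
$$A=\det(z-g),\qquad D=\det(z-g'),\qquad Q=\prod_{i=1}^{2N}(z-\mu_i).$$
The constant terms of $A$ and $D$ do not depend on $\rho$.

**Sasano case.** Put $N=2n+2$. Rescale so that $S=M_1$ and $T=M_2$ have eigenvalues $s_1^{\pm1}$ and $s_2^{\pm1}$, and $R=M_3=1+x\xi$. Let $\mu_1,\dots,\mu_{2n}$ be the eigenvalues of $M_4^{-1}$, and put $\mu_{N-1}=s_1s_2$, $\mu_N=s_1/s_2$. By (I), these $N$ numbers are algebraically independent. Put
$$g=ST,\qquad g'=SR^{-1}TR,$$
$$A=(z^2-1)\det(z-g),\quad D=(z^2-1)\det(z-g'),\quad Q=\prod_{i=1}^N(z-\mu_i)(z-\mu_i^{-1}).$$
We will see that $z^N\bar A=-A$ and $z^N\bar D=-D$.

In both cases $Q$ has simple roots. The polynomials $A$ and $D$ are monic of degree $N$, and each lies in an affine space of dimension $n$. Let $\tau$ be the Dehn twist along the curve with monodromy $g$.

**Proposition 5.** *To each $\rho\in M$ one can attach nonzero polynomials $B,C$ of degree less than $N$ such that*
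$$AD-zBC=Q.\tag{4}$$
*In the FST case they are defined up to $(B,C)\mapsto(cB,c^{-1}C)$. In the Sasano case $C=-z^{N-1}\bar B$, and $B(\pm1)$ are independent of $\rho$. Call $(A,B\otimes C)$, respectively $(A,B)$, the datum of $\rho$. Then:*

*(a) The datum defines a closed embedding of $M$.*

*(b) Let $h$ be a polynomial prime to $A$. Twisting by $h(g)$ replaces $(B,C)$ by $(\chi B,\chi^{-1}C)$ modulo $A$, where $\chi=h$ in the FST case and $\chi=h/\bar h$ in the Sasano case.*

*(c) A sequence of braid moves preserves the type of the tuple and $Q$, and interchanges $A$ and $D$.*

*Proof in the FST case.* Write $M_1=g-x\xi$ and $M_4^{-1}=g-x'\xi'$, and put $G=(z-g)^{-1}$. Then
$$\det(z-M_1)=A(1+\xi Gx),\qquad\det(z-M_4^{-1})=A(1+\xi'Gx').\tag{5}$$
Also $g'=M_1g^{-1}M_4^{-1}=g-x\xi-x'\xi'+(\xi g^{-1}x')x\xi'$. The determinant formula for a rank two perturbation gives
$$\frac DA=\det\begin{pmatrix}1+\xi Gx&\xi(g^{-1}+G)x'\\ \xi'Gx&1+\xi'Gx'\end{pmatrix}.$$
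Since $g^{-1}+G=zg^{-1}G$, equation (4) holds with
$$B=A\,\xi'Gx,\qquad C=-A\,\xi g^{-1}Gx'.$$
If $BC=0$, then $A$ divides $Q$ and $\delta$ is a product of some $\mu_i$, which is impossible.

Twisting sends $(x,\xi)$ to $(h(g)x,\xi h(g)^{-1})$, and $AG\,h(g)\equiv h(z)AG$ modulo $A$. This proves (b).

The coordinate ring of $M$ is generated by traces of words [Pr]. These are polynomials in the quantities $\operatorname{tr}g^j$, $\xi g^jx$, $\xi'g^jx'$ and $(\xi'g^jx)(\xi g^lx')$. Expanding (5), $B/A$ and $C/A$ at $0$ and $\infty$ shows that each of these is a polynomial in the datum. This proves (a).

For (c), use the tuple $(g'^{-1}M_1g',\ g'^{-1}M_3g',\ M_3^{-1}M_2M_3,\ M_4)$.

*Proof in the Sasano case.* The matrices $\alpha=S+S^{-1}$ and $\beta=T+T^{-1}$ are scalars. It follows that $g+g^{-1}$ commutes with $S$ and $T$, and that
$$\Phi:=gS-Sg=(g-g^{-1})S-\alpha g+\beta,\qquad\Phi g=g^{-1}\Phi.\tag{6}$$
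The pairs $(S,T)$ in the given classes form an irreducible variety. For a general pair, $\Phi$ is invertible and $g$ has simple eigenvalues different from $\pm1$, as direct sums of $2\times2$ pairs show. Hence $A_0=\det(z-g)$ is palindromic for every pair. The same then holds for $D_0=\det(z-g')$.

Put $\kappa=\det R$, $w=z+z^{-1}$, $\eta=z-z^{-1}$ and $\Lambda=zS^{-1}-T$. Then
$$\Lambda^{-1}=(z-g)^{-1}S=(w-g-g^{-1})^{-1}(S-z^{-1}T^{-1}).$$
For a matrix $J$, write $[J]=\xi(w-g-g^{-1})^{-1}Jx$. Define
$$p=\frac{\det(z-gR)}{A_0}=1-\xi\Lambda^{-1}Tx=1-[g]+z^{-1}[1],$$
$$q=\xi\Lambda^{-1}x=[S]-z^{-1}[T^{-1}].$$
Thus $\eta[1]=\bar p-p$, $\ \eta[T^{-1}]=q-\bar q$ and $\eta[S]=zq-z^{-1}\bar q$.

We have $RS^{-1}(z-g')=\Lambda+zx\xi S^{-1}-Tx\xi$. Taking determinants gives
$$\begin{aligned}\frac{\kappa D_0}{A_0}&=\det\begin{pmatrix}\bar p+\beta[S]-\alpha[T^{-1}]&-\bar q+(\alpha-\beta z)[1]\\ q&p\end{pmatrix}\\&=p\bar p+q\bar q+\eta^{-1}\big((\alpha-\beta z^{-1})p\bar q-(\alpha-\beta z)\bar pq\big).\end{aligned}$$
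With $u=\eta q+(\alpha-\beta z^{-1})p$, this says
$$u\bar u+\eta^2\kappa D_0/A_0=(w^2-\alpha\beta w+\alpha^2+\beta^2-4)\,p\bar p .$$
The quadratic in $w$ vanishes at $z=(s_1s_2)^{\pm1}$ and $z=(s_1/s_2)^{\pm1}$. Multiplying by $\kappa^{-1}z^2A_0^2$ therefore gives (4), with
$$B=\kappa^{-1/2}zA_0u,\qquad C=-z^{N-1}\bar B .$$
The values $B(\pm1)=\kappa^{-1/2}(\pm\alpha-\beta)\det(\pm1-M_4^{-1})$ are fixed and nonzero.

Let $a$ be a simple eigenvalue of $g$, with projector $\pi_a$. By (6), the residue of $u$ at $a$ is $\xi\pi_a\Phi x$. Twisting multiplies it by $h(a)/h(1/a)$. This proves (b) for general $(S,T,x,\xi)$, and hence for all by continuity.

By (6), every word in $S,T$ is a linear combination of the matrices $g^j$ and $g^jS$, with constant coefficients. Also
$$\operatorname{tr}(g^{j+1}S)-\operatorname{tr}(g^{j-1}S)=\alpha\operatorname{tr}g^{j+1}-\beta\operatorname{tr}g^j,$$
and $\operatorname{tr}S$, $\operatorname{tr}(g^{-1}S)$ are fixed. The numbers $\xi g^jx$ and $\xi g^jSx$ are read off from the expansions of $p$ and $q$ at $0$ and $\infty$. So all traces of words in $S,T,R$ are polynomials in the datum, which proves (a).

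For (c), use the tuple $(T_1,\ T_1^{-1}ST_1,\ T_1^{-1}RT_1,\ M_4)$, where $T_1=R^{-1}TR$. ∎

**Lemma 6.** *The map $\rho\mapsto(A,D)$ has finite fibres, and hence is dominant. Every datum of the stated form, for which $A$ has simple roots and divides $Q+zBC$, comes from a point of $M$.*

*Proof.* The pair $(A,D)$ determines the nonzero polynomial $BC$, and so determines the datum up to finitely many choices.

For the second claim, order the roots $a$ of $A$. In the Sasano case, omit $\pm1$ and keep one root from each reciprocal pair. The values $B(a),C(a)$ then serve as coordinates, subject only to
$$aB(a)C(a)=-Q(a).\tag{7}$$
This is a flat family of products of conics over an irreducible base of dimension $n$, with irreducible general fibre. There are $n$ conics in the Sasano case, and $n+1$ conics modulo one scaling in the FST case. So the data in question form an irreducible variety of dimension $2n$. The image of $M$ meets it in a closed subset of dimension $2n$, and therefore contains it. ∎

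Call a common root of $A,B,C$ **frozen**. By (4), it is a root of $Q$ and a simple root of $A$. In the Sasano case, frozen roots come in pairs $a\ne a^{-1}$.

## 4. Proof of (H1) in the FST and Sasano cases

Let $Z\subset M$ be an irreducible invariant subvariety. We show that $\dim Z=2n$.

Choose a countable algebraically closed field $\Bbbk\subset\mathbb C$ that contains the eigenvalues of the $M_i$ and over which $Z$ is defined. Let $\rho\in Z$ be generic over $\Bbbk$, and put $V=T_\rho Z$. For a list of polynomials, $\operatorname{td}$ denotes the transcendence degree over $\mathbb Q$ of their coefficients.

**Step 1: $V$ is symplectic.** Let $a=(a_1,\dots,a_s)$ be the distinct eigenvalues of $g$, with multiplicities $k_i$. Let $\mathfrak h\subset\mathbb C^s$ be the Lie algebra of the Zariski closure of the group generated by $a$ in $(\mathbb C^*)^s$. Identify $\mathbb C^s$ with the semisimple elements of $\mathbb C[g]$.

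For some $e\ge1$, the variety $Z$ contains $g^{el}\cdot\rho$ for all $l\in\mathbb Z$. Taking the Zariski closure and using Jordan decomposition gives $X_\phi\in V$ for all $\phi\in\mathfrak h$.

Since $\rho$ is generic, the $a_i$ extend holomorphically to nearby points of $Z$, with the same multiplicities and multiplicative relations. Thus $d\log a(V)\subset\mathfrak h$. If $\phi\in\mathbb C[g]$ has eigenvalues $\phi_i$, then (2) gives
$$\omega(X_\phi,v)=\sum_ik_i\phi_i\,d\log a_i(v)\qquad(v\in V).\tag{8}$$
The subspace $\mathfrak h$ is defined over $\mathbb Q$, so the form $\sum k_i\phi_i\psi_i$ is nondegenerate on it. Any $\phi\in\mathbb C[g]$ is therefore a sum $\phi'+\phi''$, where $\phi'\in\mathfrak h$ and the eigenvalue vector of $\phi''$ is orthogonal to $\mathfrak h$. By (8), $X_\phi\in V+V^\perp$.

By (2), it follows that $dA$ vanishes on $V\cap V^\perp$. The same argument applies to $D$, by Proposition 5(c). But $(A,D)$ is an immersion on $Z$ at its generic point, by Lemma 6. Hence $V\cap V^\perp=0$. Write $\dim Z=2d$.

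**Step 2: a bound for $\operatorname{td}(A)$.** In the FST case, put $\varepsilon=1$ and let $\ell$ be the number of frozen roots. In the Sasano case, put $\varepsilon=0$ and let $\ell$ be the number of frozen pairs. We claim that
$$\operatorname{td}(A)\le\dim\mathfrak h\le d+\varepsilon+\ell.\tag{9}$$
The first inequality holds because algebraic subgroups of $(\mathbb C^*)^s$ are defined over $\mathbb Q$.

Twisting does not change $g$. So by (8), the image of $\mathfrak h$ in $V$ is isotropic and has dimension at most $d$. It remains to bound the kernel. Let $\phi\in\mathfrak h$ satisfy $X_\phi=0$, regard it as a polynomial, and apply Proposition 5(b).

* In the FST case, $\phi B\otimes C=B\otimes\phi C$ modulo $A$. Hence $(\phi-c)B\equiv(\phi-c)C\equiv0$ for some constant $c$. So $\phi(a_i)=c$ unless $a_i$ is frozen.
* In the Sasano case, $\phi(a_i^{-1})=-\phi(a_i)$ because $\phi\in\mathfrak h$, and $(\phi-\bar\phi)B\equiv0$. So $\phi(a_i)=0$ unless $a_i$ is frozen.

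The kernel has dimension at most $\varepsilon+\ell$, which proves (9).

Applying this to the tuple of Proposition 5(c) gives $\operatorname{td}(D)\le d+\varepsilon+\ell'$, where $\ell'$ counts the frozen roots or pairs of that tuple. By (4), both tuples have the same product $E=BC$.

**Step 3: counting.** Put $\nu=2N-1$ in the FST case and $\nu=N$ in the Sasano case. The polynomial $E$ lies in a vector space of dimension $\nu$ defined over $\mathbb Q$. In the Sasano case this is because $z^{1-N}E$ is a polynomial in $z+z^{-1}$ of degree less than $N$.

The frozen roots of both $A$ and $D$ are multiple roots of $E$. These two sets are disjoint, because $Q=AD-zE$ has simple roots. Therefore
$$\operatorname{td}(A,D,E)-\operatorname{td}(A,D)\le\nu-2\ell-2\ell'.$$
On the other hand, the field $\mathbb Q(A,D,E)$ contains $A(0)$ and the coefficients of $Q$. These lie in $\Bbbk$ and have transcendence degree $\nu+2\varepsilon$. By Lemma 6, $(A,D)$ has transcendence degree $2d$ over $\Bbbk$. Hence
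$$2d+\nu+2\varepsilon\le\operatorname{td}(A,D,E)\le(d+\varepsilon+\ell)+(d+\varepsilon+\ell')+(\nu-2\ell-2\ell').$$
So $\ell=\ell'=0$ and equality holds throughout. In particular,
$$\operatorname{td}(D)=d+\varepsilon,\tag{10}$$
and $E$ has transcendence degree $\nu$ over $\mathbb Q(A,D)$. Thus, over this field, $B\otimes C$ is a generic rank one tensor in the FST case, and $B$ is a generic polynomial of degree less than $N$ in the Sasano case.

**Step 4: one more twist.** Let $b$ be the coefficient of $z^{N-1}$ in $B$, and put $c=C(0)/A(0)$. The operation
$$\sigma:(B,C,D)\longmapsto\Big(zB-bA,\ \frac{C-cA}{z},\ D-bC-czB+bcA\Big)$$
preserves $AD-zBC$ and multiplies $(B,C)$ by $(z,z^{-1})$ modulo $A$. So $\tau$ acts by $\sigma$ in the FST case and by $\sigma^2$ in the Sasano case.

For fixed $A$ and $D$, the new polynomial $D$ is a polynomial function of $B\otimes C$, respectively $B$, defined over $\mathbb Q(A,D)$. The image of this function has dimension $n$:

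* In the FST case, $b=0$ and $c=1$ give $D-zB$, where $B$ is any polynomial of degree at most $N-2$.
* In the Sasano case, any monic $B$ of degree $N-2$ gives $D+A-z^2B+z^{N-2}\bar B$. Its coefficients of $z^{n+2},\dots,z^{2n+1}$ are arbitrary.

By Step 3, $D(\tau\rho)$ therefore has transcendence degree $n$ over $\mathbb Q(A,D)$. Its constant term is $D(0)$, which is transcendental in the FST case. So $\operatorname{td}(D(\tau\rho))=n+\varepsilon$.

But $\tau\rho$ is a generic point of the invariant subvariety $\tau Z$, which also has dimension $2d$. Equation (10) for $\tau Z$ gives $d=n$. ∎

## 5. Proof of (H2) and (H3) in the FST and Sasano cases

**(H2).** Let $f$ be the twist function of the curve with monodromy $M_2M_3$, and put $f_l=f\circ\tau^l$. Each $f_l$ is a twist function.

In the FST case,
$$\operatorname{tr}(M_2^{-1}M_3)=\text{const}+(\xi'g^{-1}x)(\xi g^{-1}x'),$$
and $M_2$ is a linear combination of $1$ and $M_2^{-1}$. In the Sasano case, $\kappa^{1/2}B(0)=-\xi Tx-\beta$.

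Where $A$ has simple roots $a_i$, write $B/A=\sum u_i/(z-a_i)$ and $C/A=\sum v_i/(z-a_i)$. By Proposition 5(b), up to a fixed invertible affine transformation,
$$f_l=\sum_{i,j}\frac{u_iv_j}{a_i}\Big(\frac{a_i}{a_j}\Big)^l\quad\text{(FST)},\qquad f_l=\sum_i\frac{u_i}{a_i}\,a_i^{2l}\quad\text{(Sasano)}.$$
Fix $e\ge1$ and a general $\rho$. By Lemma 6 and (7), all $u_i,v_i$ are nonzero. Moreover the numbers $(a_i/a_j)^e$ with $i\ne j$, respectively $a_i^{2e}$ with $a_i\ne\pm1$, are distinct and different from $1$.

Suppose that a tangent vector is killed by all $df_l$ with $l\in e\mathbb Z$. Sequences $\zeta^j$ and $j\zeta^j$ with distinct nonzero bases $\zeta$ are linearly independent.

* In the FST case, the vector is therefore killed by $d(a_i/a_j)$ and $d(u_iv_j)$ for $i\ne j$. Since $\prod a_i$ is fixed, it is killed by each $da_i$, and then by $d(u_iv_i)$ because of (7).
* In the Sasano case, it is killed by $da_i$ and $du_i$ for $a_i\neq\pm1$, while $B(\pm1)$ are fixed.

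By Proposition 5(a), the vector is zero. So for every $e$, the $df_l$ with $l\in e\mathbb Z$ span $T^*M$ generically.

Taking $e=1$ shows that the $f_l$ do not all Poisson commute. Since $\tau$ preserves $\omega$, there is $e\ge1$ such that $\{f_l,f_{l+e}\}\not\equiv0$ for all $l$. Take $\mathcal F=\{f_l:l\in e\mathbb Z\}$.

**(H3).** If $A$ has simple roots whose ratios are roots of unity, then $\rho$ is periodic under $\tau$. By Lemma 6, there are infinitely many such points.

On the ambient space of data, $\tau$ fixes $A$ and acts linearly on the other component. So at a fixed point of $\tau^e$, each eigenvalue of $d\tau^e$ is $1$ or has the form $(a_i/a_j)^e$, respectively $a_i^{2e}$.

Let $\rho_0$ be the point at which $\mu_1,\dots,\mu_n$ are frozen. It exists by Lemma 6 and is unique by (7). In the FST case the remaining root of $A$ is $a_0=\delta/(\mu_1\cdots\mu_n)$. In the Sasano case the remaining roots are the $\mu_i^{-1}$ and $\pm1$.

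The point $\rho_0$ is fixed by $\tau$. For $i\le n$, let $B(\mu_i)$ vary while $C(\mu_i)$ remains zero. This gives a line in $M$ through $\rho_0$. On it, $\tau$ acts by the scalar $\mu_i/a_0$, respectively $\mu_i^2$.

Now let $\rho$ be as in (H3).

*FST case.* We have $z^eB\equiv cB$ and $z^{-e}C\equiv c^{-1}C$ for some $c$. So all non-frozen roots of $A$ have the same $e$-th power. Let $F$ be the set of frozen roots; then $|F|\le n$ because $B\ne0$. Up to roots of unity, each other root equals
$$a'=\Big(\delta\Big/\prod_{\mu\in F}\mu\Big)^{1/(N-|F|)}.$$
Up to a root of unity, $\mu_1/a_0$ must be a ratio of two roots of $A$. Comparing exponents of $\delta$ shows that $|F|=n$ and that this ratio is $\mu/a'$ with $\mu\in F$. Comparing exponents of the $\mu_i$ gives $F=\{\mu_1,\dots,\mu_n\}$. Thus $\rho=\rho_0$.

*Sasano case.* For each $i\le n$, some root $a$ of $A$ has $a^{2e}=\mu_i^{2e}\ne1$. Since $z^{2e}B\equiv B$, this root is frozen. It is then a root of $Q$, so $a=\mu_i$. Thus $\rho=\rho_0$. ∎

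## 6. Proof of Theorem 4 in the Garnier case

The case $m=4$ is the FST case with $n=1$. Let $m\ge5$ and use induction on $m$. Rescale so that $M_i\in SL_2$ has eigenvalues $\lambda_i^{\pm1}$, with the $\lambda_i$ algebraically independent. The functions $f_{ij}=\operatorname{tr}M_iM_j$, $i\ne j$, are twist functions.

Two noncommuting $2\times2$ matrices have only scalars as common centralizer. This gives:

$(*)$ If the $e$-th power of the Dehn twist along $\gamma$ fixes $\rho$, then either $g^e=\pm1$, or the matrices on one side of $\gamma$ commute.

**There is no finite orbit.** Suppose that $\rho$ has finite orbit. If two adjacent matrices commute after some braid moves, replace them by their product. The resulting $(m-1)$-tuple satisfies (I). It has finite orbit, since its braids lift by doubling a strand. This contradicts the induction hypothesis.

Otherwise, by $(*)$, every non-peripheral simple closed curve has monodromy of finite order. In the Fricke identity
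$$f_{12}f_{23}+f_{13}+\operatorname{tr}(M_1M_2M_3M_2^{-1})=\operatorname{tr}M_1\operatorname{tr}M_3+\operatorname{tr}M_2\operatorname{tr}(M_1M_2M_3),$$
all traces other than the $\operatorname{tr}M_i$ are then algebraic numbers. This contradicts (I).

**Spanning.** Let $v_i\in\mathfrak{sl}_2$ be the traceless part of $M_i$. Up to constants, the $f_{ij}$ are the entries of the Gram matrix of the $v_i$. If the $v_i$ span $\mathfrak{sl}_2$, a first-order deformation preserving this matrix is an infinitesimal conjugation. So the $df_{ij}$ then span $T^*_\rho M$.

For any given $\rho$, we can arrange this by at most one braid move. Indeed, if the $v_i$ do not span, then by irreducibility they span a plane $\Pi$ that is not a Borel subalgebra. Choose noncommuting $M_i,M_{i+1}$. Since $\prod M_j=1$, the $v_j$ with $j\ne i+1$ already span $\Pi$. The only $\operatorname{Ad}M_i$-stable planes containing $v_i$ are Borel subalgebras. So $M_iv_{i+1}M_i^{-1}\notin\Pi$, as required.

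**A computation.** Let $i,j,l$ be distinct, and let $Z$ be an irreducible invariant subvariety on which $f_{jl}$ is nonconstant. Braid moves bring $M_i,M_j,M_l$ next to each other in their cyclic order. The twist flow of $f_{jl}$ then fixes $M_i$ and conjugates $M_j,M_l$ by the centralizer of their product $g$. By Lemma 3, this flow preserves $Z$.

At a general point of $Z$, write $g=\operatorname{diag}(a,a^{-1})$. The pair $M_j,M_l$ is irreducible, so both off-diagonal entries of $M_j$ are nonzero. Along the flow,
$$f_{ij}=\text{const}+\zeta(M_j)_{12}(M_i)_{21}+\zeta^{-1}(M_j)_{21}(M_i)_{12}.\tag{11}$$
This is nonconstant unless $M_i$ is diagonal. If $M_i$ is diagonal at the general point, then $f_{ij}$ is a nonconstant affine function of
$$(M_j)_{11}=\frac{a\operatorname{tr}M_j-\operatorname{tr}M_l}{a-a^{-1}}.$$
In either case $f_{ij}$ is nonconstant on $Z$.

**(H1).** Let $Z$ be irreducible and invariant. It is not a point. Choose generating loops so that the $df_{ij}$ span $T^*M$ at a smooth point of $Z$. Some $f_{ij}$ is then nonconstant on $Z$, and by the computation all are. By Lemma 3, all $H_{f_{ij}}$ are tangent to $Z$. Hence $Z=M$.

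**(H2).** Take $\mathcal F=\{f_{ij}\}$. A product of two or more noncentral semisimple classes of $SL_2$ contains all matrices of trace $\ne\pm2$. Since $m\ge5$, a general triple $M_i,M_j,M_l$ therefore extends to a point of $M$. By (11), $\{f_{ij},f_{jl}\}\not\equiv0$, so the graph is connected.

**(H3).** Let $\tau$ be the twist along the curve with monodromy $g=M_1\cdots M_{m-2}$. It belongs to the twist function $f_{m-1,m}$, so it has infinitely many periodic points.

Let $\rho_0$ be the point with $M_i=\operatorname{diag}(\lambda_i,\lambda_i^{-1})$ for $i\le m-2$. The pair $M_{m-1},M_m$ with product $g^{-1}$ is irreducible and unique up to diagonal conjugation. So $\rho_0$ is well defined, and it is fixed by $\tau$. Deform $M_1,M_2$ to upper triangular matrices with the same product. This shows that $a^2$ is an eigenvalue of $d\tau$ at $\rho_0$, where $a=\lambda_1\cdots\lambda_{m-2}$.

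Suppose that $\tau^e\rho=\rho$, and let $a'^{\pm1}$ be the eigenvalues of $g$ at $\rho$. By $(*)$, we can lift $\tau^e$ to a map of tuples that conjugates one side by $g^{\pm e}$ and fixes the given tuple. This lift preserves $g$. Its differential is the identity modulo $\ker dg$, and on $\ker dg$ it acts by $\operatorname{Ad}g^{\pm e}$ on one side. So its eigenvalues lie in $\{1,a'^{\pm2e}\}$.

If $a^{2e}$ occurs, then $g$ has infinite order, so one side is commutative. Independence of the $\lambda_i$ forces this side to be $M_1,\dots,M_{m-2}$, with $\lambda_1,\dots,\lambda_{m-2}$ on a common eigenline. Thus $\rho=\rho_0$. ∎

## 7. From dense orbits to independence

Let $Y$ be any quasi-projective algebraic structure on the complex manifold $M$. The group $\Gamma$ need only act holomorphically on $Y$.

Irreducible components and closures of constructible sets agree in the algebraic and analytic senses. So components of invariant subvarieties of $Y^k$ are invariant, as are closures of invariant constructible sets. Let $\Delta_k\subset M^k$ be the set of tuples with two equal entries, with $\Delta_1=\emptyset$.

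**Theorem 7.** *Every invariant Zariski closed subset of $Y^k$ equals $Y^k$ or is contained in $\Delta_k$.*

*Proof.* Let $W\subset Y^k$ be irreducible, closed, invariant and not contained in $\Delta_k$. We use induction on $k$.

**The case $k=1$.** By (H1), $W$ is Zariski dense in the affine variety $M$. So no $f\in\mathcal F$ is constant on $W$, and the $H_f$ span $TM$ at some smooth point of $W$. By Lemma 3 they are all tangent to $W$. Hence $W=Y$.

**Setup for $k\ge2$.** Let $p_i:W\to Y^{k-1}$ omit the $i$-th factor. By induction, each $p_i$ is dominant. Let $W^\circ$ be the set of smooth points at which all $p_i$ are submersions. It is Zariski open, dense and invariant. By induction applied to the complement of $p_k(W^\circ)$,
$$p_k(W^\circ)\supset Y^{k-1}\setminus\Delta_{k-1}.\tag{12}$$
For $w=(\rho_1,\dots,\rho_k)\in W^\circ$, put $V_w=\ker dp_k\subset T_{\rho_k}M$. These spaces form a holomorphic vector bundle $V$.

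**A dichotomy.** We claim that each $f\in\mathcal F$ satisfies one of the following on all of $W^\circ$:
$$\text{(i)}\ \ df(V_w)=0,\qquad\qquad\text{(ii)}\ \ H_f(\rho_k)\in V_w .$$
Put $F(w)=(f(\rho_1),\dots,f(\rho_{k-1}))$. If $F(w)\in\Theta_f^{k-1}$, a power of $\tau_f$ preserves $W$ and fixes $\rho_1,\dots,\rho_{k-1}$. A further power preserves the component through $w$ of the fibre of $p_k$. By Lemma 3, (i) or (ii) holds at $w$.

The function $f$ attains all but finitely many values as regular values. So by (12), there is $w_0\in W^\circ$ at which $F$ is a submersion and $F(w_0)\in(-2,2)^{k-1}$. A holomorphic function near $w_0$ that vanishes on $F^{-1}(\Theta_f^{k-1})$ is zero. Therefore the two analytic sets defined by (i) and (ii) cover a neighbourhood of $w_0$. Since $W^\circ$ is connected, one of them is all of $W^\circ$. This proves the claim.

If $f$ satisfies (i) and $f'$ satisfies (ii), then $\{f,f'\}$ vanishes on the image of $W^\circ$ in the last factor. This image is open, so $\{f,f'\}\equiv0$. By the connectedness in (H2), either all $f\in\mathcal F$ satisfy (i) or all satisfy (ii). By the spanning property, $V$ has rank $0$ or $2n$. Rank $2n$ gives $W=Y^k$.

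**Excluding rank $0$.** Suppose that $V=0$. Then $\dim W=2n(k-1)$, and every $p_i$ is étale on $W^\circ$. The closure of $p_k(W\setminus W^\circ)$ is invariant and has smaller dimension, so it lies in $\Delta_{k-1}$. Thus the fibres of $p_k$ outside $\Delta_{k-1}$ are finite, nonempty and contained in $W^\circ$.

Take $\tau$ and $\rho_0$ from (H3). Choose distinct periodic points $\rho_1=\rho_0,\rho_2,\dots,\rho_{k-1}$, and a point $w=(\rho_1,\dots,\rho_k)\in W$ above them. Since the fibre is finite, some $\tau^e$ preserves $W$ and fixes $w$.

As $p_i$ is étale at $w$, each $T_{\rho_i}M$ maps isomorphically onto the normal space $T_wM^k/T_wW$. These isomorphisms commute with $d\tau^e$. So $d\tau^e$ has the same eigenvalues at all the $\rho_i$, and (H3) gives $\rho_i=\rho_0$ for all $i$.

For $k\ge3$, this contradicts $\rho_1\ne\rho_2$. For $k=2$, the invariant closed set $\{\rho:(\rho,\rho)\in W\}$ is nonempty, so it equals $Y$. By dimension $W=\Delta_2$, again a contradiction. ∎

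## 8. Proofs of the main results

We use the Riemann–Hilbert correspondence in the following standard form [De, IS]. Suppose that no two distinct exponents at a pole differ by an integer, and that all tuples in $M$ are irreducible. Then:

* Logarithmic connections on $\mathbb P^1$ with the prescribed residue classes form a smooth quasi-projective family $\mathcal Y\to\mathcal T$.
* This family contains $\mathcal P\times\mathcal T$ as the open set where the bundle is trivial.
* Over the universal cover $\widetilde{\mathcal T}$, monodromy identifies $\mathcal Y$ biholomorphically with $M\times\widetilde{\mathcal T}$. The vector fields (1) become $\partial/\partial t_j$, and deck transformations act on $M$ through $\Gamma$.

*Proof of Theorem 1.* First assume (I). Let $\mathcal W$ be the Zariski closure over $\mathbb C$ of $(y_1,\dots,y_k,t)$ in the $k$-fold fibre power of $\mathcal Y$. Since the $y_i$ are solutions, its ideal is stable under the vector fields (1).

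The pullback of $\mathcal W$ to $\widetilde{\mathcal T}$ is therefore $W\times\widetilde{\mathcal T}$, where $W$ is $\Gamma$-invariant. The set $W$ is Zariski closed in $Y^k$, where $Y$ is a fibre of $\mathcal Y$. It is not contained in $\Delta_k$, because the $y_i$ are distinct. By Theorem 7, $W=Y^k$. This proves the theorem under (I).

Now let $\vartheta=(\vartheta_1,\dots,\vartheta_s)$ be any generic tuple of exponent differences. The system is defined over $\mathbb Q(\vartheta)$. A counterexample to the theorem amounts to a proper irreducible subvariety of $\mathcal P^k\times\mathcal T$ that dominates $\mathcal T$, lies in no diagonal, and is tangent to the vector fields. So the validity of the theorem is unchanged when an automorphism of $\mathbb C$ is applied to $\vartheta$.

Let $\Sigma$ be the Zariski closure of $\vartheta$ over $\overline{\mathbb Q}$. By genericity, the coordinate functions on $\Sigma$ are $\mathbb Q$-linearly independent modulo constants. By Ax's theorem [Ax], the functions $\exp(2\pi\sqrt{-1}\,\vartheta_j)$ on $\Sigma$ are then algebraically independent over $\mathbb C$.

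By Baire's theorem, some $\vartheta'\in\Sigma(\mathbb C)$ is generic over $\overline{\mathbb Q}$ and satisfies (I). An automorphism of $\mathbb C$ carries $\vartheta$ to $\vartheta'$. ∎

*Proof of Corollary 2.* (1) We may assume that $K$ is algebraically closed. Suppose that $e=\operatorname{trdeg}_KK(y)>0$. The Zariski closure $Z$ of $y$ over $K$ is defined over a subfield of some finite transcendence degree $c$ over $\mathbb C(t)$.

The fraction field of the $k$-th tensor power of $K(y)$ over $K$ is a differential field. It contains $k$ distinct solutions, all lying on $Z$. Theorem 1 gives $2nk\le c+ke$ for every $k$. Hence $e=2n$.

(2) By Theorem 1, $y$ is not algebraic over $K_0$. Suppose that it first becomes algebraic at the step $K\subset L$. By (1), this step has transcendence degree at least $2n$, so it is strongly normal.

Take a copy $L'$ of $L$ over $K$ that is algebraically independent from $L(y)$ over $K$. Then $y$ is algebraic over $LL'$ but not over $L'$. By the definition of strong normality, $LL'$ is generated over $L'$ by constants. Adjoin them one at a time. Then $y$ becomes algebraic in a step of transcendence degree at most $1$, which contradicts (1). ∎

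## References

[AMM] A. Alekseev, A. Malkin, E. Meinrenken, *Lie group valued moment maps*, J. Differential Geom. 48 (1998).

[Ax] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).

[BM] S. Bronstein, A. Maret, *Tykhyy's conjecture on finite mapping class group orbits*, arXiv:2409.04379.

[CL] S. Cantat, F. Loray, *Dynamics on character varieties and Malgrange irreducibility of Painlevé VI equation*, Ann. Inst. Fourier 59 (2009).

[De] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163 (1970).

[FISS] K. Fuji, K. Inoue, K. Shinomiya, T. Suzuki, *Higher order Painlevé system of type $D^{(1)}_{2n+2}$ and monodromy preserving deformation*, arXiv:1011.0276.

[FJM] J. Freitag, R. Jaoui, R. Moosa, *When any three solutions are independent*, Invent. Math. 230 (2022).

[FS1] K. Fuji, T. Suzuki, *The sixth Painlevé equation arising from $D_4^{(1)}$ hierarchy*, J. Phys. A 39 (2006).

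[FS2] K. Fuji, T. Suzuki, *Higher order Painlevé system of type $D^{(1)}_{2n+2}$ arising from integrable hierarchy*, arXiv:0704.2574.

[G1] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

[G2] W. Goldman, *Ergodic theory on moduli spaces*, Ann. of Math. 146 (1997).

[GT] A. S. Golsefidy, N. Tamam, *Closure of orbits of the pure mapping class groups in the character variety*, Proc. Natl. Acad. Sci. USA (2025).

[HLR] T. Hausel, E. Letellier, F. Rodriguez-Villegas, *Arithmetic harmonic analysis on character and quiver varieties*, I: Duke Math. J. 160 (2011); II: Adv. Math. 234 (2013).

[IS] M. Inaba, M.-H. Saito, *Moduli of regular singular parabolic connections with given spectral type on smooth projective curves*, J. Math. Soc. Japan 70 (2018).

[LLL] Y. H. J. Lam, A. Landesman, D. Litt, *Finite braid group orbits on $SL_2$-character varieties*, arXiv:2308.01376.

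[Ma] K. Matsuda, *Rational solutions of the Sasano system of type $D_5^{(1)}$*, arXiv:1007.2697.

[Na] J. Nagloo, *Algebraic independence of generic Painlevé transcendents: $P_{\rm III}$ and $P_{\rm VI}$*, Bull. London Math. Soc. 52 (2020).

[Ni1] K. Nishioka, *A note on the transcendency of Painlevé's first transcendent*, Nagoya Math. J. 109 (1988).

[Ni2] K. Nishioka, *Algebraic independence of Painlevé first transcendents*, Funkcial. Ekvac. 47 (2004).

[NP] J. Nagloo, A. Pillay, *On the algebraic independence of generic Painlevé transcendents*, Compos. Math. 150 (2014).

[Pr] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).

[St] Ts. Stoyanova, *Non-integrability of the Sasano system of type $D_5^{(1)}$ and Stokes phenomena*, SIGMA 21 (2025), 020; see also arXiv:2402.14351 and arXiv:2512.01767.

[Su] T. Suzuki, *A class of higher order Painlevé systems arising from integrable hierarchies of type A*, Contemp. Math. 593 (2013).

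[Ts] T. Tsuda, *UC hierarchy and monodromy preserving deformation*, arXiv:1007.3450.

[Um] H. Umemura, *Second proof of the irreducibility of the first differential equation of Painlevé*, Nagoya Math. J. 117 (1990).

[Wa] H. Watanabe, *Birational canonical transformations and classical solutions of the sixth Painlevé equation*, Ann. Scuola Norm. Sup. Pisa 27 (1998).
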